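\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{mainquestion}[theorem]{Main Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}{Lemma}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1: }}{\kern2pt$\Box$\par\bigskip}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\of}{\subseteq}
\newcommand{\restrict}{\mathbin{\upharpoonright}}
\newcommand{\forces}{\Vdash}
\newcommand{\dom}{\mathop{\rm dom}}

\begin{document}
\title{The partition relation $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent with $2^{\aleph_0}=\aleph_2$}
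\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}\footnotetext{MSC: 03E02, 03E35, 03E55. Keywords: square bracket relation, term forcing, side conditions, strongly proper forcing.}}

\begin{quotation}\footnotesize\noindent{\bf Abstract.} Relative to large cardinals, it is consistent that the continuum is $\aleph_2$ and that every coloring of the pairs of reals with finitely many colors takes at most two colors on some uncountable set.
\end{quotation}

The relation $\mu\to[\aleph_1]^2_{n,2}$ says that whenever the pairs from a set of size $\mu$ are colored with $n$ colors, some uncountable subset has pairs of at most two colors. For $n=3$ it is written $\mu\to[\aleph_1]^2_3$. We prove, from large cardinals, that the continuum can satisfy this relation for every finite $n$ while being equal to $\aleph_2$, the least value for which this could happen.

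Sierpi\'nski \cite{Sie33} colored a pair of reals according to whether the usual order agrees on it with a fixed well-order, and showed that both colors appear on every uncountable set. Erd\H os asked whether the same can be done with three colors. It can under the Continuum Hypothesis \cite{EHR65}. Indeed, $\aleph_1\not\to[\aleph_1]^2_3$ is provable outright: Galvin and Shelah \cite{GS73} obtained four colors, and Todor\v cevi\'c \cite{Tod87} obtained $\aleph_1$ many. Shelah \cite{She88} showed, however, that $2^{\aleph_0}\to[\aleph_1]^2_{n,2}$ is consistent, in a model whose continuum is a former large cardinal. He has since treated higher dimensions \cite{She92} and larger homogeneous sets \cite{She00}, and has announced \cite{She26} relations $\aleph_l\to[\aleph_k]^2_{n,2}$ together with $2^{\aleph_0}=\aleph_m$, for suitable finite $k<l<m$.

Colorings by Cohen names are easy to analyze, but Cohen reals themselves work against the relation, for a familiar reason.

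\begin{observation}{\rm(Folklore)}\label{Luzin}
If there is a Luzin set of size continuum, then $2^{\aleph_0}\not\to[\aleph_1]^2_3$.
\end{observation}

One colors a pair of points of a Luzin subset of $2^\omega$ by their first place of difference, modulo $3$. An uncountable subset is somewhere dense, and so it has pairs of every color. In our model, each real is added by a countable forcing, and yet such Luzin sets must be avoided. The problem that we address appears in the list of Erd\H os problems \cite[\#474]{Blo}, and to our knowledge it has remained open.

\begin{mainquestion}
Is $2^{\aleph_0}\to[\aleph_1]^2_3$ consistent with $2^{\aleph_0}=\aleph_2$?
\end{mainquestion}

Granted large cardinals, it is.

\begin{maintheorem}\label{Main}
Suppose that $\kappa$ is inaccessible and the measurable cardinals below $\kappa$ form a stationary set. Then there is a proper forcing extension in which $2^{\aleph_0}=\aleph_2=\kappa$ and $\aleph_2\to[\aleph_1]^2_{n,2}$ for every finite $n$.
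\end{maintheorem}

A cardinal with a normal measure concentrating on measurable cardinals is more than enough. The proof occupies the remainder of the paper, apart from a brief application at the end.

Our argument has a parallel in the method by which Hamkins and Woodin \cite{HW05} forced the Necessary Maximality Principle for c.c.c.~forcing. They use a finite support product of term posets. A generic filter of terms, once evaluated, becomes a generic filter for a forcing met elsewhere in the construction, and this allows them to change the order in which their extension was made. We use terms for the same purpose. At a measurable stage $\lambda$ of an iteration, we add a two-colored set $H\of\lambda$, together with a finite support family of terms for the tail of the iteration after an unspecified stage $\beta<\lambda$. Although $H$ is added last, the terms let us regard a countable piece of it as having been added before the tails belonging to the later points $\beta\in H$. Unlike those of \cite{HW05}, our terms are evaluated at an ordinal rather than by a generic filter.

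Three ingredients are borrowed. The iteration has the form introduced by Neeman \cite{Nee14}, which develops Todor\v cevi\'c's use of models as side conditions \cite{Tod84}. The property that we carry through it is a relative form of Mitchell's strong genericity \cite{Mit05}. And the two surviving colors are selected by a density argument of the kind used by Shelah \cite{She88} and, in a form closer to ours, by Raghavan and Todor\v cevi\'c \cite{RT20}.

We begin with the side conditions. Fix $\kappa$ as in the Main Theorem and a well-order $<^*$ of $V_\kappa$. Let $\A_\alpha=(V_\alpha,\in,<^*)$ and $\A=\A_\kappa$. A {\it stage} is an inaccessible $\alpha\leq\kappa$ with $\A_\alpha\prec\A$. A stage below $\kappa$ is {\it active} if it is measurable and {\it passive} otherwise. We also count $0$ as passive. For active $\lambda$, let $U_\lambda$ be the $<^*$-least normal measure on $\lambda$ concentrating on nonmeasurable cardinals. It concentrates on passive stages.

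The {\it transitive nodes} are the sets $V_\alpha$ for stages $\alpha<\kappa$, and the {\it small nodes} are the countable $M\prec\A$. A {\it side condition} is a finite set of nodes, closed under intersections, which can be listed so that each belongs to the next. This is an instance of Neeman's poset of models of two types.

\begin{fact}{\rm(Neeman \cite[\S2, especially Corollary 2.31]{Nee14})}\label{Neeman}
If $s$ is a side condition and $X\in s$, then $s\cap X$ is a side condition. If $t\in X$ is a side condition with $s\cap X\of t$, then the closure $s^*$ of $s\cup t$ under intersections is a side condition, and $s^*\cap X=t$. When $X$ is transitive, $s^*=s\cup t$.
\end{fact}

Write $H_\alpha$ for $H((2^\alpha)^+)$. If $M$ is a small node and $\alpha\in M$ is a stage, then $M\cap H_\alpha$ is the {\it trace} of $M$ at $\alpha$. When $\alpha\notin M$, there is no trace.

\begin{lemma}\label{Traces}
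If $s$ is a side condition and $V_\alpha\in s$, then the traces at $\alpha$ of the nodes of $s$ are linearly ordered by $\in$. Those which belong to the trace of a given $M\in s$ are traces of nodes in $s\cap M$.
\end{lemma}

\begin{proof}
Let $W$ be the first transitive node of $s$ after $V_\alpha$, or $V_\kappa$ if there is none. If $M\in s$ has a trace at $\alpha$, then $M\cap W$ is a node of $s$ with the same trace, and $V_\alpha\in M\cap W\in W$. The nodes between $V_\alpha$ and $W$ are small and consecutive, so they are linearly ordered by $\in$, and their traces are ordered in the same way. In particular, if the trace of $M'$ belongs to that of $M$, then $M'\cap W\in M$.
\end{proof}

We define posets $\P_\gamma\of V_\gamma$ by recursion on the stages $\gamma\leq\kappa$. For active $\lambda$, Definition \ref{Iterand} will provide a $\P_\lambda$-name $\dot\Q_\lambda$ for a poset. For now, it is enough to know that its conditions $q$ are elements of the ground model $H_\lambda$, that its order does not depend on the generic filter, and that each $q$ includes a finite chain of models $\N^q$. A condition in $\P_\gamma$ is a pair $p=(s_p,w_p)$, where $s_p\of V_\gamma$ is a side condition and $w_p$ is a function on a finite set of active stages, such that for every $\lambda\in\dom w_p$:
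\begin{itemize}
\item $V_\lambda\in s_p$;
\item $p\restrict\lambda=(s_p\cap V_\lambda,w_p\restrict\lambda)$ is in $\P_\lambda$ and forces $w_p(\lambda)\in\dot\Q_\lambda$;
\item every trace at $\lambda$ of a node of $s_p$ belongs to $\N^{w_p(\lambda)}$.
\end{itemize}
We put $p'\leq p$ if $s_{p'}\supseteq s_p$ and $w_{p'}(\lambda)$ is defined and extends $w_p(\lambda)$ for every $\lambda\in\dom w_p$. Thus $\P_\gamma=\P_\kappa\cap V_\gamma$. Let $\P_0$ consist of the empty condition. The recursion will be uniform, so that $\P_\lambda$ and $\dot\Q_\lambda$ are definable in $\A$ from $\lambda$.

\begin{lemma}\label{Transitive}
Suppose that $p\in\P_\gamma$, $V_\beta\in s_p$ and $x\leq p\restrict\beta$ in $\P_\beta$. Then
$$x\wedge p=(s_x\cup s_p,\ w_x\cup w_p\restrict[\beta,\gamma))$$
is a condition. If $\beta$ is active, we may moreover set its value at $\beta$ to be any $q$ which $x$ forces into $\dot\Q_\beta$, provided that $\N^q$ contains the traces of $s_p$ at $\beta$ and that $q$ extends $w_p(\beta)$ when this is defined.
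\end{lemma}

\begin{proof}
The union $s_x\cup s_p$ is a side condition by Fact \ref{Neeman}. A small node $M\in s_p$ has the same traces below $\beta$ as $M\cap V_\beta\in s_x$, and the nodes of $s_x$ have no traces at or above $\beta$. The forcing requirement at the remaining coordinates $\lambda$ holds by induction, since the restriction to $\lambda$ has only been strengthened.
\end{proof}

A node {\it occurs} in a filter $G$ if it is in $s_p$ for some $p\in G$. By Lemma \ref{Transitive}, if $G\of\P_\gamma$ is $V$-generic and $V_\beta$ occurs in $G$, then $G_\beta=G\cap\P_\beta$ is $V$-generic, and $V[G]$ is a generic extension of $V[G_\beta]$ by
$$\P_\gamma/G_\beta=\{\,p\in\P_\gamma\mid V_\beta\in s_p\hbox{ and }p\restrict\beta\in G_\beta\,\}.$$
For $\beta=0$, this notation means $\P_\gamma$ itself.

Next we introduce the terms. Fix an active $\lambda$, write $\P=\P_\lambda$ and $U=U_\lambda$, and let $G\of\P$ be $V$-generic. The phrase ``almost all'' refers to $U$. A {\it term} is a function $r:\lambda\to\P$ in $V$ such that $V_\beta\in s_{r(\beta)}$ for almost all $\beta$. By normality, $r(\beta)\restrict\beta$ has a constant value $r^-$ for almost all $\beta$. Put $r'\leq r$ if $r'(\beta)\leq r(\beta)$ for almost all $\beta$. In $V[G]$, the {\it term poset} is the preorder
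$$\T=\{\,r\mid r\hbox{ is a term and }r^-\in G\,\}.$$
If $j$ is the ultrapower embedding by $U$, then $\T$ is a presentation of $j(\P)/G$.

A {\it model} is a countable $N\prec(H_\lambda,\in,<^*)$ in $V$ having $U$, $\P$ and $\A_\lambda$ as elements. Every trace at $\lambda$ is a model. We call $N$ {\it present} if the small node $N\cap V_\lambda$ occurs in $G$. For $\beta<\lambda$, let
$$N^\beta=\{\,h(\beta)\mid h\in N\hbox{ and }h:\lambda\to V_\lambda\,\}.$$
This is a small node containing $\beta$, because it is closed under the Skolem functions of $\A_\lambda$. Let $N^\dagger$ be the model generated by $N\cup\{N\}$, and say that $\beta$ is {\it typical} for $N$ if $\beta\in\bigcap(U\cap N^\dagger)$. Almost every $\beta$ is typical for $N$. Such a $\beta$ is a passive stage, it is typical for every model in $N$, and a subset of $\lambda$ in $N$ contains $\beta$ just in case it is in $U$. By normality, it follows that $N^\beta\cap V_\beta=N\cap V_\lambda$.

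\begin{lemma}\label{Terms}\
\begin{enumerate}
\item[\rm(a)] If $r\in\T$, $x\in G$ and $\langle D_\beta\mid\beta<\lambda\rangle\in V$ is a sequence of dense subsets of $\P$, then there is $r'\leq r$ in $\T$ with $(r')^-\leq x$ and $r'(\beta)\in D_\beta$ for almost all $\beta$.
\item[\rm(b)] If $r\in\T$ and $Z\in U$, then $r(\beta)\in G$ for some $\beta\in Z$.
\item[\rm(c)] Suppose that $N$ is a model, $\beta\in\bigcap(U\cap N)$ and $\langle X_\alpha\mid\alpha<\lambda\rangle\in N$ is a sequence of subsets of $\P$. If there is $p\in G\cap X_\beta$ with $V_\beta\in s_p$, then there is $r\in\T$ with $r(\alpha)\in X_\alpha$ for almost all $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\leq r^-$, then $y\wedge r(\beta)$ is a condition for almost all $\beta$. This gives (b) by genericity. Extending these conditions into $D_\beta$ produces a term $r'\leq r$ with $(r')^-\leq y$, which gives (a) by genericity. For (c), let $Y_y$, for $y\in\P$, be the set of $\alpha$ for which some $p'\in X_\alpha$ has $V_\alpha\in s_{p'}$ and $p'\restrict\alpha=y$. By normality, almost every $\alpha$ has the property that $\alpha\in Y_y$ implies $Y_y\in U$, for all $y\in\P\cap V_\alpha$. The set of these $\alpha$ is in $N$, so it contains $\beta$. Hence $Y_{p\restrict\beta}\in U$. Choosing witnesses, we obtain the required term $r$, with $r^-=p\restrict\beta\in G$.
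\end{proof}

Suppose now that $\dot c\of V_\lambda$ is a $\P$-name for a coloring $c:[\lambda]^2\to n$, where $n$ is finite. For a term $u$ and a color $k$, let $A(u,k)$ be the set of $\alpha<\lambda$ for which some $u'\leq u$ in $\T$ satisfies $u'(\beta)\forces\dot c(\alpha,\beta)=k$ for almost all $\beta$. Let $\dot A(u,k)$ be the canonical name for this set. It shrinks as $u$ is strengthened, and by Lemma \ref{Terms}(a) we have $\bigcup_{k<n}A(u,k)=\lambda$ whenever $u\in\T$.

Say that $r$ {\it rejects} $(u,k)$ if $r(\alpha)\forces\alpha\notin\dot A(u,k)$ for almost all $\alpha$. For $r,u\in\T$, write $r\lhd_k u$ if there are no $r'\leq r$ and $u'\leq u$ in $\T$ such that $r'$ rejects $(u',k)$. Given a set $K$ of colors, write $r\lhd u$ if $r\lhd_k u$ for some $k\in K$, and $r\bowtie u$ if both $r\lhd u$ and $u\lhd r$. A term $r\in\T$ is {\it good} if every extension of $r$ in $\T$ has extensions $r_0\bowtie r_1$. All these properties persist when the terms are strengthened.

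\begin{lemma}\label{Good}
For some set $K$ of at most two colors, there is a good term.
\end{lemma}

\begin{proof}
We claim that any $r,u\in\T$ have extensions $r'\lhd_k u'$ for some $k$. If not, then by treating the colors one at a time we find extensions $r',u'\in\T$ such that $r'$ rejects $(u',k)$ for every $k<n$. We may assume $(r')^-\leq(u')^-$. For almost all $\alpha$, the condition $r'(\alpha)$ then forces that $u'\in\T$ and that $\alpha$ is in none of the sets $A(u',k)$, which is impossible.

If the lemma fails, then by treating the finitely many sets $K$ one at a time we find $r\in\T$ having no extensions $r_0\bowtie r_1$ for any $K$ of size at most two. But two applications of the claim give $r_0,r_1\leq r$ with $r_0\lhd_k r_1$ and $r_1\lhd_{k'}r_0$, for some $k$ and $k'$.
\end{proof}

If $\N$ is a finite set of models and $F\of\lambda$ is finite, say that a term $r$ {\it covers} $(\N,F)$ if for almost all $\beta$, we have $N^\beta\in s_{r(\beta)}$ for every $N\in\N$ and $r(\beta)\forces\dot c(\alpha,\beta)\in K$ for every $\alpha\in F$. This too persists under strengthening. We can now complete the recursion.

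\begin{definition}\label{Iterand}\rm
In $V[G]$, the poset $\Q=\Q_\lambda$ consists of the tuples $q=(\dot c,K,\N,F,E)$ with the following properties.
\begin{enumerate}
\item[(i)] $\dot c\in V$ is a name as above, and $K$ is a set of at most two colors.
\item[(ii)] $\N$ is a finite set of present models containing $\dot c$, linearly ordered by $\in$.
\item[(iii)] $F\of\lambda$ is finite. If $\alpha<\beta$ are in $F$, then $c(\alpha,\beta)\in K$, and some $N\in\N$ contains $\alpha$ but not $\beta$.
\item[(iv)] If $N\in\N$ and $\beta\in F\setminus N$, then $\beta$ is typical for $N$, and both $V_\beta$ and $N^\beta$ occur in $G$.
\item[(v)] $E\of\T$ is finite and nonempty, and there exist {\it labels} $\ell_z\in\T$, for $z\in F\cup E$, and {\it threads} $\theta_e\in\T$, for $e\in E$, such that:
\begin{itemize}
\item each label is good and belongs to every model in $\N$;
\item $\ell_z\bowtie\ell_{z'}$ whenever $z\neq z'$;
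\item $\ell_\beta(\beta)\in G$ for every $\beta\in F$;
\item $\theta_e$ extends $e$ and $\ell_e$ and covers $(\N,F)$, for every $e\in E$.
\end{itemize}
\end{enumerate}
One extends a condition by keeping $\dot c$ and $K$ and enlarging $\N$, $F$ and $E$.
\end{definition}

The set $F$ approximates the two-colored set. We call the members of $E$ {\it promises}, since $e\in E$ commits us to leaving room for a later point $\beta$ with $e(\beta)\in G$. The labels and threads are not part of the condition, and an extension is free to use different ones.

If $M$ is a small node and $p\in\P_\gamma\cap M$, let $p+M$ be the result of adding $M$ to $s_p$, closing under intersections, and adding $M\cap H_\lambda$ to the chain of each $w_p(\lambda)$. Any extension of $p$ having $M$ as a node includes all of this. Notice also that $(p+M)\restrict\beta=(p\restrict\beta)+(M\cap V_\beta)$ when $V_\beta\in s_p$. Most of the work in the Main Theorem goes into the following.

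\begin{theorem}\label{Strong}
Let $\gamma\leq\kappa$ be a stage and $M\in V_\gamma$ a small node.
\begin{enumerate}
\item[\rm(1)] If $p\in\P_\gamma\cap M$, then $p+M\in\P_\gamma$.
\item[\rm(2)] Suppose that $\beta\in M$ is passive, $G_\beta\of\P_\beta$ is $V$-generic, and $D\in V[G_\beta]$ is a dense subset of $(\P_\gamma/G_\beta)\cap M$. Then every $p\in\P_\gamma/G_\beta$ with $M\in s_p$ is compatible in $\P_\gamma/G_\beta$ with a member of $D$.
\end{enumerate}
\end{theorem}

In (2), it follows that the members of $(\P_\gamma/G_\beta)\cap M$ incompatible with $p$ are not dense there. So $p$ has a {\it reduct}, that is, a condition in $(\P_\gamma/G_\beta)\cap M$ all of whose extensions in this set are compatible with $p$.

The proof is by induction on $\gamma$. In the next five lemmas we keep the notation $\lambda$, $\P$, $G$, $\T$ and $\Q$, and we assume that Theorem \ref{Strong} holds at the active stage $\lambda$.

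If $N$ is present, then (2), with $\beta=0$, shows that $G$ meets within $N$ every dense subset of $\P$ that belongs to $N$. Thus $N[G]\prec H_\lambda[G]$ and $N[G]\cap V=N$. We shall use this in two ways. First, if there are terms with some property expressed in $H_\lambda[G]$ from $G$ and parameters in $N$, then there are such terms in $N$. We refer to this as {\it elementarity}. For example, every $q\in\Q\cap N$ has labels and threads in $N$. Second, such a property holds of given elements of $N$ exactly when this is forced by a member of $G\cap N$. Its restriction to $N$ therefore belongs to $V[G_\beta]$ whenever $V_\beta$ occurs in $G$ and $N\cap V_\lambda\of V_\beta$. We refer to this as {\it locality}.

\begin{sublemma}\label{Reducts}
Let $N$ be present.
\begin{enumerate}
\item[\rm(a)] If $r\in\T\cap N$, then the term $r+N$ defined by $\beta\mapsto r(\beta)+N^\beta$ is in $\T$.
\item[\rm(b)] If $q\in\Q\cap N$, then adding $N$ to $\N^q$ produces a condition in $\Q$.
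\item[\rm(c)] If $r\in\T$ covers $(\{N\},\emptyset)$, then $r$ has a reduct $\bar r\in\T\cap N$, meaning that every extension of $\bar r$ in $\T\cap N$ is compatible with $r$ in $\T$. If $r$ extends $\ell\in\T\cap N$ and covers $(\N_0,F_0)\in N$, for a name $\dot c\in N$, then $\bar r$ can be chosen to do so as well.
\end{enumerate}
\end{sublemma}

\begin{proof}
We have $(r+N)^-=r^-+(N\cap V_\lambda)$, which is in $G$ because $r^-\in G$ and $N$ is present. This proves (a). For (b), choose labels and threads for $q$ in $N$, and replace each thread $\theta_e$ by $\theta_e+N$.

For (c), we know for almost all $\beta$ that $\P_\beta$ forces every condition of $\P/\dot G_\beta$ having the node $N^\beta$ to have a reduct in $N^\beta$. By \L o\'s's theorem, the corresponding statement holds for $j(\P)/G$ and the node represented by $\beta\mapsto N^\beta$. As $N$ is countable, the elements of this node are those represented by functions $\lambda\to V_\lambda$ in $N$. So $r$ has a reduct. Being compatible with $r$, this reduct has an extension below $\ell$ that covers $(\N_0,F_0)$. By elementarity it has one in $N$, which is again a reduct.
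\end{proof}

The next lemma plays the part of the fundamental property of term forcing in \cite{HW05}. It says that evaluation at $\beta$ matches a generic filter of terms with a piece of $G$.

\begin{sublemma}\label{Evaluation}
Suppose that $\beta$ is typical for $N$ and that $V_\beta$ and $N^\beta$ occur in $G$. Then
$$g=\{\,r\in\T\cap N\mid r(\beta)\in G\,\}$$
is a $V[G_\beta]$-generic filter on $\T\cap N$. Moreover, if $\langle X_\alpha\mid\alpha<\lambda\rangle\in N$ is a sequence of open subsets of $\P$ and $G$ meets $X_\beta$, then some $r\in g$ has $r(\alpha)\in X_\alpha$ for almost all $\alpha$.
\end{sublemma}

\begin{proof}
The model $N$ is present, since $N\cap V_\lambda=N^\beta\cap V_\beta$. Because $\beta$ is typical, terms $r,r'\in N$ satisfy $r(\beta)\restrict\beta=r^-$, and $r'\leq r$ just in case $r'(\beta)\leq r(\beta)$. For the same reason, every condition in $N^\beta$ with the node $V_\beta$ is the value at $\beta$ of a term in $N$. So evaluation at $\beta$ maps $\T\cap N$ onto $(\P/G_\beta)\cap N^\beta$, preserving the order in both directions. By Theorem \ref{Strong}(2), $g$ meets every dense subset of $\T\cap N$ in $V[G_\beta]$.

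Given the sets $X_\alpha$, consider those $r\in\T\cap N$ which either satisfy $r(\alpha)\in X_\alpha$ for almost all $\alpha$, or else have no such extension in $\T$. They form a dense set by elementarity, and it is in $V[G_\beta]$ by locality. Take such an $r$ in $g$. Since $G$ contains a member of $X_\beta$ below $r(\beta)$, Lemma \ref{Terms}(c), applied to the sets $\{\,p\in X_\alpha\mid p\leq r(\alpha)\,\}$, excludes the second alternative. This proves the last assertion. Finally, $g$ is upward closed, and it is directed because for $r,r'\in g$ we may take $X_\alpha$ to be the set of common extensions of $r(\alpha)$ and $r'(\alpha)$.
\end{proof}

In the following two lemmas, $\dot c$ and $K$ are fixed, and all the models mentioned contain $\dot c$.

\begin{sublemma}\label{Split}
Suppose that $\N$ is a finite $\in$-chain of present models, that $\ell$ is good and belongs to each of them, and that $\theta\leq\ell$ in $\T$ covers $(\N,\emptyset)$. Then there are $\ell^0\bowtie\ell^1$ below $\ell$, belonging to each model in $\N$, and $\theta^0,\theta^1\leq\theta$ in $\T$, such that $\theta^0\leq\ell^0$ and $\theta^1\leq\ell^1$.
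\end{sublemma}

\begin{proof}
If $\N$ is empty, take $\ell^0\bowtie\ell^1$ below $\theta$ and let $\theta^i=\ell^i$. Otherwise, let $N$ be the least model in $\N$, and let $\bar\theta\leq\ell$ be a reduct of $\theta$ in $N$. Since $\ell$ is good, elementarity gives $\ell^0\bowtie\ell^1$ below $\bar\theta$ in $N$. Each $\ell^i$ has a common extension $\theta^i$ with $\theta$.
\end{proof}

We use this as follows. To {\it split} a promise is to apply Lemma \ref{Split} to its label and thread, to keep $(\ell^0,\theta^0)$ as its new label and thread, and to set $(\ell^1,\theta^1)$ aside as a {\it spare pair}. Requirement (v) continues to hold. The spare label is good and stands in the relation $\bowtie$ to all the other labels, including any spare labels set aside earlier. The spare thread extends the promise and covers whatever $\theta$ did.

\begin{sublemma}\label{Point}
Suppose that $N$ is present, $\beta$ is typical for $N$, and $\ell,\theta\in\T\cap N$ satisfy $\ell\lhd\theta$ and $\ell(\beta)\in G$. Then $\theta$ has an extension in $\T$ that covers $(\{N\},\{\beta\})$.
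\end{sublemma}

\begin{proof}
Fix $k\in K$ with $\ell\lhd_k\theta$. It suffices to show that $\beta\in A(\theta+N,k)$. The sequence of sets
$$X_\alpha=\{\,p\leq\ell(\alpha)\mid p\forces\alpha\notin\dot A(\theta+N,k)\,\}$$
belongs to $N^\dagger$. If $\beta\notin A(\theta+N,k)$, then $G$ meets $X_\beta$, and Lemma \ref{Terms}(c), applied to $N^\dagger$, gives an extension of $\ell$ in $\T$ that rejects $(\theta+N,k)$. As $\theta+N$ extends $\theta$ in $\T$, this contradicts $\ell\lhd_k\theta$.
\end{proof}

We come now to the change of order described earlier. The part of the $\Q$-generic filter that lies in a model $N$ of its chain is generic over the extension as it stood before the points outside $N$ were reached.

\begin{sublemma}\label{Reorder}
Suppose that $q=(\dot c,K,\N,F,E)\in\Q$ and $N\in\N$. Let $D\of\Q\cap N$ contain an extension of every condition in $\Q\cap N$ whose first three coordinates are $\dot c$, $K$ and $\N\cap N$. If $D\in V[G_\beta]$ for every $\beta\in F\setminus N$, then $q$ is compatible with a member of $D$.
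\end{sublemma}

\begin{proof}
Let $\N_0=\N\cap N$ and $F_0=F\cap N$, and list $F\setminus N$ as $\beta_1<\cdots<\beta_m$. Let $g_i$ be the $V[G_{\beta_i}]$-generic filter on $\T\cap N$ given by Lemma \ref{Evaluation}. For $i<m$, some $N'\in\N$ contains $\beta_i$ but not $\beta_{i+1}$. Necessarily $N\in N'$, so $N^{\beta_i}\in N'\cap V_\lambda\of V_{\beta_{i+1}}$, and therefore $g_i\in V[G_{\beta_{i+1}}]$. By the product lemma, if $m>0$, then $g_1\times\cdots\times g_m$ is $V[G_{\beta_1}]$-generic for $(\T\cap N)^m$.

Fix labels $\ell_z$ and threads $\theta_e$ for $q$. For each $e\in E$, let $\bar e\in N$ be a reduct of $\theta_e$ that extends $\ell_e$ and covers $(\N_0,F_0)$. For each $i$, requirements (iii)--(v) show that $G$ contains an extension of $\ell_{\beta_i}(\beta_i)$ which has the nodes $(N')^{\beta_i}$ for $N'\in\N_0$ and forces $\dot c(\alpha,\beta_i)\in K$ for $\alpha\in F_0$. So by Lemma \ref{Evaluation} there is $r_i\in g_i$ that extends $\ell_{\beta_i}$ and covers $(\N_0,F_0)$.

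Call a tuple $(u_1,\ldots,u_m)\in(\T\cap N)^m$ {\it suitable} if there is $q'=(\dot c,K,\N',F',E')$ in $D$, with $\N_0\of\N'$, $F_0\of F'$ and $\bar e\in E'$ for all $e\in E$, and there are in $N$ labels $\ell'_z$ and threads $\theta'_e$ for $q'$, as well as further terms $\ell'_{\beta_1},\ldots,\ell'_{\beta_m}$, such that:
\begin{itemize}
\item each $\ell'_{\beta_i}$ is good and belongs to every model in $\N'$;
\item $\ell'_z\bowtie\ell'_{z'}$ for distinct $z,z'\in F'\cup E'\cup\{\beta_1,\ldots,\beta_m\}$;
\item each $u_i$ extends $\ell'_{\beta_i}$ and covers $(\N',F')$.
\end{itemize}
The ordinals $\beta_i$ serve here only as indices. So when $m>0$, the set of suitable tuples is in $V[G_{\beta_1}]$, by locality and the hypothesis on $D$.

We claim that it is dense below $(r_1,\ldots,r_m)$. Given $v_i\leq r_i$ in $\T\cap N$, turn the $v_i$ into promises by forming
$$\bar q=(\dot c,K,\N_0,F_0,\{\,\bar e\mid e\in E\,\}\cup\{v_1,\ldots,v_m\}).$$
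This is in $\Q\cap N$. Indeed, (i)--(iv) are inherited from $q$, since a model of $\N$ separating two points of $F_0$ is in $\N_0$. For (v), the points keep their labels, the promise $\bar e$ receives $\ell_e$, the promise $v_i$ receives $\ell_{\beta_i}$, and each promise is its own thread. (A promise listed more than once receives any one of its labels.) Take $q'\leq\bar q$ in $D$, with its labels and threads. Split the promises $v_1,\ldots,v_m$ in turn, and let $(\ell'_{\beta_i},u_i)$ be the spare pairs. By elementarity, all of this can be done in $N$. The tuple $(u_1,\ldots,u_m)$ is suitable and $u_i\leq v_i$, which proves the claim.

Consequently there is a suitable tuple with $u_i\in g_i$ for every $i$. If $m=0$, this is just the claim itself. Fix $q'$, $\ell'_z$ and $\theta'_e$ witnessing suitability. We show that
$$q''=(\dot c,K,\N\cup\N',F\cup F',E\cup E')$$
is a condition. Since $q'\in N$, the models form a chain, and $N$ separates the points of $F'$ from the $\beta_i$. Each $\beta_i$ is typical for $N$, and hence for every model in $\N'$. Because $u_i\in N$ covers $(\N',F')$, the condition $u_i(\beta_i)\in G$ has the node $(N')^{\beta_i}$ for every $N'\in\N'$, and it forces $\dot c(\alpha,\beta_i)\in K$ for every $\alpha\in F'$. The models of $\N\setminus\N_0$ include $F'$. Thus (i)--(iv) hold.

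For (v), use the labels $\ell'_z$. They lie in all the models of $q''$, and $\ell'_{\beta_i}(\beta_i)\in G$ because $u_i\in g_i$. For each $e\in E\setminus E'$, split the promise $\bar e$ of $q'$ inside $N$, and call the spare pair $(\ell'_e,u_e)$. Since $u_e\in N$ extends the reduct $\bar e$, it has a common extension with $\theta_e$. This common extension is below $e$ and $\ell'_e$, and it covers both $(\N',F')$ and $(\N,F)$, so it is a thread for $e$ in $q''$.

It remains to extend the thread $\theta'_e\in N$ of each $e\in E'$. List $\N\setminus\N_0$ as $N=N_1\in\cdots\in N_b$. Suppose that $\theta\leq\theta'_e$ is in $\T\cap N_a$ and covers all the models and points of $q''$ that belong to $N_a$, as $\theta'_e$ does for $a=1$. By (iii), at most one point $\beta$ of $F$ lies in $N_{a+1}\setminus N_a$, or outside $N_a$ if $a=b$. If there is no such point, pass to $\theta+N_a$. If there is one, then $\ell'_\beta\lhd\ell'_e$ and $\theta\leq\ell'_e$, so Lemma \ref{Point} gives an extension of $\theta$ covering $(\{N_a\},\{\beta\})$. When $a<b$, we can take the extension in $N_{a+1}$ by elementarity. After $b$ steps, we have a thread for $e$ in $q''$.
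\end{proof}

The last lemma concerns $\P_\gamma$, and we assume in it that Theorem \ref{Strong} holds at all the stages below $\gamma$.

\begin{sublemma}\label{Amalgam}
Suppose that $p\in\P_\gamma$, that $M\in s_p$ is small, and that $t\in\P_\gamma\cap M$ satisfies $s_p\cap M\of s_t$. Let $\eta\in M$ be either $0$ or a stage with $V_\eta\in s_p$, such that $M\cap\dom w_p\of\eta+1$. Let $x\in\P_\eta$ extend $p\restrict\eta$ and $t\restrict\eta$. If $\eta\in\dom w_p$, assume also that $\eta\in\dom w_t$ and that $x$ forces into $\dot\Q_\eta$ some $q$ extending both $w_p(\eta)$ and $w_t(\eta)$. Then $p$ and $t$ have a common extension $y$ with $y\restrict\eta=x$.
\end{sublemma}

\begin{proof}
Let $s^*$ be the closure of $s_p\cup s_t$ under intersections. By Fact \ref{Neeman}, it is a side condition with $s^*\cap M=s_t$. If $\eta>0$, then $V_\eta$ is in both $s_p$ and $s_t$. Every node of $s^*\cap V_\eta$ is therefore an intersection of nodes from $(s_p\cup s_t)\cap V_\eta$, and so belongs to $s_x$. Hence $s_y=s_x\cup s^*$ is a side condition. Let $w_y$ agree with $w_x$ below $\eta$, which is legitimate as in Lemma \ref{Transitive}. We define $w_y(\lambda)$ for the $\lambda\geq\eta$ in $\dom w_p\cup\dom w_t$ in increasing order, knowing inductively that $y\restrict\lambda$ is a condition which includes the parts of $p$ and $t$ below $\lambda$.

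If $\lambda=\eta\in\dom w_p$, let $w_y(\lambda)=q$. If $\lambda>\eta$ is in $\dom w_p$, let $w_y(\lambda)=w_p(\lambda)$. Here $\lambda\notin M$, so $\lambda\notin\dom w_t$ and $s_t$ has no traces at $\lambda$. In either case, the chain of $w_y(\lambda)$ contains the traces of $s_p$ and of $s_t$. It therefore contains those of $s^*$, which are intersections of these.

Otherwise $\lambda\in\dom w_t\setminus\dom w_p$. By Lemma \ref{Traces}, the traces of $s^*$ at $\lambda$ form an $\in$-chain, and those below $M\cap H_\lambda$ already belong to the chain of $w_t(\lambda)$. The others have $w_t(\lambda)$ as an element, and $y\restrict\lambda$ forces them to be present, since $V_\lambda\in s^*$. Add them one at a time to $w_t(\lambda)$ to obtain $w_y(\lambda)$. By Lemma \ref{Reducts}(b), $y\restrict\lambda$ forces the result to be in $\dot\Q_\lambda$.
\end{proof}

With these lemmas in hand, we carry out the induction.

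\medskip
\begin{proof}[Proof of Theorem \ref{Strong}]
Assume the theorem below $\gamma$. For (1), apply Lemma \ref{Amalgam}, with $\eta=0$, to the conditions $(\{M\},\emptyset)$ and $p$. The common extension constructed there is $p+M$.

For (2), let $p$ and $D$ be given. The condition $(s_p\cap M,\emptyset)$ is in $(\P_\gamma/G_\beta)\cap M$. If $M\cap\dom w_p\of\beta$, extend this condition to $t\in D$, take $x\in G_\beta$ below $p\restrict\beta$ and $t\restrict\beta$, and apply Lemma \ref{Amalgam} with $\eta=\beta$.

Otherwise, let $\lambda$ be the largest element of $M\cap\dom w_p$. Since $\beta$ is passive, $\beta<\lambda$. Let $G\of\P_\lambda$ be $V$-generic, extending $G_\beta$ and containing $p\restrict\lambda$. Put $q=w_p(\lambda)$ and $N=M\cap H_\lambda$, so that $N\in\N^q$. By the induction hypothesis for the node $M\cap V_\lambda$, the filter $G$ is $M$-generic, so that $G\cap M$ is directed, and $G$ meets every dense subset of $(\P_\lambda/G_\beta)\cap M$ in $V[G_\beta]$. Let
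$$D'=\{\,w_t(\lambda)\mid t\in D,\ s_p\cap M\of s_t,\ \lambda\in\dom w_t\hbox{ and }t\restrict\lambda\in G\,\}.$$
This is a subset of $\Q_\lambda\cap N$ defined from $D$ and $G\cap M$. It therefore lies in $V[G_{\beta'}]$ for every point $\beta'$ of $q$ outside $N$, because $\beta\in M\cap V_\lambda\of V_{\beta'}$.

Suppose that $\bar q\in\Q_\lambda\cap N$ has the chain $\N^q\cap N$. This chain contains the traces of $s_p\cap M$ at $\lambda$. Since $G$ is $M$-generic, there is $x_0\in G\cap M$ forcing $\bar q\in\dot\Q_\lambda$, with $s_p\cap M\cap V_\lambda\of s_{x_0}$. For any $x\leq x_0$ in $(\P_\lambda/G_\beta)\cap M$, Lemma \ref{Transitive} shows that
$$(s_x\cup(s_p\cap M),\ w_x\cup\{(\lambda,\bar q)\})$$
is a condition in $(\P_\gamma/G_\beta)\cap M$, and so it has an extension $t\in D$. The restrictions $t\restrict\lambda$ arising in this way form a set in $V[G_\beta]$ that is dense below $x_0$ in $(\P_\lambda/G_\beta)\cap M$. One of them is in $G$, and so $\bar q$ has an extension in $D'$.

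Lemma \ref{Reorder} now provides $t\in D$, as in the definition of $D'$, such that $q$ and $w_t(\lambda)$ have a common extension $q''\in\Q_\lambda$. Choose $x\in G$ below $p\restrict\lambda$ and $t\restrict\lambda$ forcing $q''\in\dot\Q_\lambda$. By Lemma \ref{Amalgam}, with $\eta=\lambda$, there is $y\leq p,t$ with $y\restrict\lambda=x$. In particular, $y\in\P_\gamma/G_\beta$, as required.
\end{proof}

The lemmas above are now available at every active stage. They also show that the two-colored set is large.

\begin{lemma}\label{Unbounded}
Let $\lambda$ be active and $G\of\P_\lambda$ be $V$-generic. For every $\xi<\lambda$, every $q\in\Q_\lambda$ has an extension with a point above $\xi$.
\end{lemma}

\begin{proof}
Let $q=(\dot c,K,\N,F,E)$. By Theorem \ref{Strong}(1) and genericity, some present model $N$ contains $q$ and $\xi$. Inside $N$, choose labels and threads for $q$, and split one of the promises to obtain a spare pair $(\ell,u)$. By Lemmas \ref{Reducts}(a) and \ref{Terms}(b), there is $\beta$, typical for $N$, with $u(\beta)+N^\beta\in G$. Then $\beta>\xi$ and $\ell(\beta)\in G$. Since $u$ covers $(\N,F)$, the tuple $(\dot c,K,\N\cup\{N\},F\cup\{\beta\},E)$ satisfies (i)--(iv). For (v), give $\beta$ the label $\ell$, and extend each thread by Lemma \ref{Point}.
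\end{proof}

\begin{proof}[Proof of Main Theorem \ref{Main}]
We force with $\P_\kappa$. If $\chi$ is a large regular cardinal and $X\prec H(\chi)$ is countable with $\A,\P_\kappa\in X$, then $M=X\cap V_\kappa$ is a small node. By Theorem \ref{Strong}, with $\beta=0$, the condition $p+M$ is $X$-generic for every $p\in\P_\kappa\cap X$. So $\P_\kappa$ is proper. It thus preserves $\omega_1$, and ordinals of uncountable cofinality retain uncountable cofinality. Let $G\of\P_\kappa$ be $V$-generic.

A condition can be extended by any sufficiently high transitive node, so $V_\alpha$ occurs in $G$ for unboundedly many passive $\alpha$. For such an $\alpha$, the traces at $\alpha$ of the nodes occurring in $G$ cover $V_\alpha$, by Theorem \ref{Strong}(1). By Lemma \ref{Traces} they form an $\in$-chain of countable sets, which has length at most $\omega_1$. Hence every ordinal below $\kappa$ has size at most $\aleph_1$ in $V[G]$.

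We shall need a simple form of reflection. Suppose that $B\of V_\kappa$ is in $V$ and that $\dot f$ is a name for a function from $B$ to $\kappa$. For club many $\lambda<\kappa$, every condition in $V_\lambda$ has, for each $b\in B\cap V_\lambda$, an extension in $V_\lambda$ deciding $\dot f(b)$ to be an ordinal below $\lambda$. By our hypothesis on $\kappa$, there are arbitrarily large active stages $\lambda$ of this kind. For each of them, these decisions define a $\P_\lambda$-name $\dot f_\lambda\of V_\lambda$ for a function into $\lambda$, and any condition with the node $V_\lambda$ forces that $\dot f_\lambda$ names the restriction of $\dot f$ to $V_\lambda$.

Taking $B=\omega_1$, we see that every function from $\omega_1$ to $\kappa$ is bounded, and so $\kappa=\aleph_2$ in $V[G]$. Taking $B=\omega$, we see that every real is in some $V[G_\lambda]$, and so $2^{\aleph_0}\leq\kappa$. Suppose that $2^{\aleph_0}<\kappa$. Then all the reals lie in $V[G_\beta]$ for some passive $\beta>0$ such that $V_\beta$ occurs in $G$. By genericity, there is $X\in V$ as above with $\beta\in X$ and with $M=X\cap V_\kappa$ occurring in $G$. As $M$ is countable, $G\cap M\in V[G_\beta]$. By Theorem \ref{Strong}(2), the complement of $G$ cannot be dense in $(\P_\kappa/G_\beta)\cap M$, so there is a condition $p$ in this poset all of whose extensions there are in $G$. Since $X[G_\beta]\prec H(\chi)[G_\beta]$ and $X[G_\beta]\cap V=X$, any two extensions of $p$ in $\P_\kappa/G_\beta$ are compatible. But then $V[G]=V[G_\beta]$, which is absurd, because $\P_\beta$ has size $\beta$ and does not collapse $\beta^+$. So $2^{\aleph_0}=\aleph_2$.

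Finally, let $\dot c$ be a name for a coloring of $[\kappa]^2$ with $n$ colors, and let $p\in\P_\kappa$. Choose an active $\lambda$ with $p\in\P_\lambda$ at which $\dot c$ reflects to a name $\dot c_\lambda$. By Lemma \ref{Good}, there are $x\leq p$ in $\P_\lambda$, a set $K$ of at most two colors and a term $r$, such that $x$ forces $r$ to be good for $\dot c_\lambda$ and $K$. Then $x$ forces that $q=(\dot c_\lambda,K,\emptyset,\emptyset,\{r\})$ is in $\dot\Q_\lambda$, with $r$ as its own label and thread. So
$$p^*=(s_x\cup\{V_\lambda\},\ w_x\cup\{(\lambda,q)\})$$
is a condition below $p$. Suppose that $p^*\in G$, and let $H$ be the union of the sets $F$ appearing in $w_y(\lambda)$ for $y\in G$. Any two points of $H$ lie in one such $F$, so all pairs from $H$ have their color in $K$. By Lemmas \ref{Unbounded} and \ref{Transitive}, $H$ is unbounded in $\lambda$. Since $\lambda$ has uncountable cofinality in $V[G]$, the set $H$ is uncountable. As $p$ was arbitrary, $\aleph_2\to[\aleph_1]^2_{n,2}$ holds in $V[G]$.
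\end{proof}

We do not know whether large cardinals are necessary for the conclusion of the Main Theorem. The conclusion itself is sharp in several respects. The two colors cannot be reduced to one \cite{Sie33}, and the uncountable set cannot be required to have size $\aleph_2$, since $2^{\aleph_0}\not\to[2^{\aleph_0}]^2_{\aleph_0}$ by \cite{GS73}. Pairs cannot be replaced with triples, since $\aleph_2\not\to[\aleph_1]^3_{\aleph_0}$ by \cite{Tod94}. Nor can $n$ be infinite, because the first place of difference takes infinitely many values on any infinite subset of $2^\omega$.

We end by observing that in our model, Sierpi\'nski's example accounts for all finite colorings of the pairs of reals.

\begin{corollary}
Relative to the hypothesis of the Main Theorem, the following is consistent with $2^{\aleph_0}=\aleph_2$. For every well-order of the reals and every coloring of the pairs of reals with finitely many colors, there is an uncountable set on which the color of a pair depends only on whether the well-order agrees on it with the usual order.
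\end{corollary}

\begin{proof}
In the model of the Main Theorem, color each pair by its given color together with its Sierpi\'nski color. On some uncountable set, this combined coloring has at most two values. Both Sierpi\'nski colors appear on that set, and so each of them is accompanied there by just one of the given colors.
\end{proof}

\begin{thebibliography}{EHR65}

\bibitem[Blo]{Blo} T.~F. Bloom. Erd\H os problems, Problem \#474. {\tt https://www.erdosproblems.com/474}.

\bibitem[EHR65]{EHR65} P.~Erd\H os, A.~Hajnal, and R.~Rado. Partition relations for cardinal numbers. {\em Acta Math. Acad. Sci. Hungar.}, 16:93--196, 1965.

\bibitem[GS73]{GS73} F.~Galvin and S.~Shelah. Some counterexamples in the partition calculus. {\em J. Combin. Theory Ser. A}, 15:167--174, 1973.

\bibitem[HW05]{HW05} J.~D. Hamkins and W.~H. Woodin. The Necessary Maximality Principle for c.c.c.~forcing is equiconsistent with a weakly compact cardinal. {\em Math. Log. Q.}, 51:493--498, 2005.

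\bibitem[Mit05]{Mit05} W.~J. Mitchell. Adding closed unbounded subsets of $\omega_2$ with finite forcing. {\em Notre Dame J. Formal Logic}, 46:357--371, 2005.

\bibitem[Nee14]{Nee14} I.~Neeman. Forcing with sequences of models of two types. {\em Notre Dame J. Formal Logic}, 55:265--298, 2014.

\bibitem[RT20]{RT20} D.~Raghavan and S.~Todor\v cevi\'c. Proof of a conjecture of Galvin. {\em Forum Math. Pi}, 8:e15, 2020.

\bibitem[She88]{She88} S.~Shelah. Was Sierpi\'nski right? I. {\em Israel J. Math.}, 62:355--380, 1988.

\bibitem[She92]{She92} S.~Shelah. Strong partition relations below the power set: consistency; was Sierpi\'nski right? II. In {\em Sets, Graphs and Numbers (Budapest, 1991)}, pages 637--668. North-Holland, 1992.

\bibitem[She00]{She00} S.~Shelah. Was Sierpi\'nski right? IV. {\em J. Symbolic Logic}, 65:1031--1054, 2000.

\bibitem[She]{She26} S.~Shelah. Consistency of square bracket partition relation. Preprint.

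\bibitem[Sie33]{Sie33} W.~Sierpi\'nski. Sur un probl\`eme de la th\'eorie des relations. {\em Ann. Scuola Norm. Sup. Pisa (2)}, 2:285--287, 1933.

\bibitem[Tod84]{Tod84} S.~Todor\v cevi\'c. A note on the proper forcing axiom. In {\em Axiomatic Set Theory}, volume 31 of {\em Contemp. Math.}, pages 209--218. Amer. Math. Soc., 1984.

\bibitem[Tod87]{Tod87} S.~Todor\v cevi\'c. Partitioning pairs of countable ordinals. {\em Acta Math.}, 159:261--294, 1987.

\bibitem[Tod94]{Tod94} S.~Todor\v cevi\'c. Some partitions of three-dimensional combinatorial cubes. {\em J. Combin. Theory Ser. A}, 68:410--437, 1994.

\end{thebibliography}
\end{document}
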